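\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{exa}[theo]{Example}
\newtheorem{rem}[theo]{Remark}

\newcommand{\CC}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ip}[2]{\langle#1,#2\rangle}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{The optimal precision exponent of product formulas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A \emph{product formula} approximates $e^{-i(H_1+\cdots+H_m)}$ by a product of exponentials $e^{-icH_j}$ with real coefficients $c$. We prove that a formula with error at most $\eps$ on all Hermitian matrices with $\sum\norm{H_j}\le1$ must contain
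\[\Omega\bigl((\log(1/\eps)/\log\log(1/\eps))^2\bigr)\]
exponentials of each $H_j$. Nothing is assumed about the size, the signs or the partial sums of the coefficients, or about the order of the formula. The same bound holds for linear combinations of product formulas with polylogarithmic weights. We also construct formulas with $O(\log^2(1/\eps))$ exponentials of each $H_j$. The optimal length is therefore $m\log^{2+o(1)}(1/\eps)$, and product formulas cannot reach the dependence on the precision achieved by quantum signal processing.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

A \emph{product formula} of length $L$ is an expression
\[e^{-ic_1H_{j_1}}e^{-ic_2H_{j_2}}\cdots e^{-ic_LH_{j_L}}\]
with real coefficients $c_1,\dots,c_L$. Let $L_m(\eps)$ be the least length of a formula that is within $\eps$ of $e^{-i(H_1+\cdots+H_m)}$ for all Hermitian matrices with $\sum_j\norm{H_j}\le1$, and write $\lambda=\log(1/\eps)$. We show that, for all $m\ge2$ and all small $\eps$,
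\[c\,m\,\frac{\lambda^2}{\log^2\lambda}\ \le\ L_m(\eps)\ \le\ C\,m\,\lambda^2\]
with absolute constants $c,C>0$ (Theorems~\ref{T:lower} and~\ref{T:upper}). The lower bound is the main contribution.

Product formulas go back to Lie and Trotter~\cite{Tr}. The symmetric formula of order two is due to Strang~\cite{St}, and formulas of every order were given by Suzuki~\cite{Su} and Yoshida~\cite{Yo}. Lloyd~\cite{Ll} made them a basic tool of quantum simulation. By optimizing over the order, Berry, Ahokas, Cleve and Sanders~\cite{BACS} obtained $L_m(\eps)\le e^{O(\sqrt\lambda)}$ for fixed $m$. Quantum algorithms with ancillas do much better: at fixed evolution time, $\Theta(\lambda/\log\lambda)$ queries to a sparse Hamiltonian are necessary and sufficient~\cite{BCCKS,LC}. This raises the question of how close product formulas can come.

Murota, Dai and Koczor~\cite{MDK} recently reduced the overhead $e^{O(\sqrt\lambda)}$ exponentially. Their paper is the closest to ours, and we claim no priority for the existence of formulas of polylogarithmic length. Our construction is included to show that the exponent in the lower bound is the right one. As for lower bounds, those known to us either apply to general algorithms, and then do not exceed $\lambda/\log\lambda$ in the present setting, or concern the error of one particular formula~\cite{HHBFY}. They leave open the possibility of product formulas of length $\lambda^{1+o(1)}$. Theorem~\ref{T:lower} excludes this.

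The paper is laid out as follows.

Section~\ref{S:formulas} contains the definitions. Besides product formulas we admit their linear combinations, since the lower bound covers these at no extra cost.

Section~\ref{S:realizations} is pure linear algebra. We consider a Hermitian matrix $W$ and a matrix $T=WS$ with $S$ bounded. We suppose that one matrix coefficient is exponentially small on every word containing $W$, and is close to a prescribed exponential series on the powers of $T$. Theorem~\ref{T:dimension} bounds the size of these matrices from below. The use of Hankel matrices and Gramians to bound the dimension of a realization is classical~\cite{Fl,Mo}, but here the Hankel matrix alone gives only a linear bound. The quadratic bound comes from counting the eigenvalues of the Gramian in many disjoint ranges of magnitude.

In Section~\ref{S:corners} we attach to a formula a family of nested sums, indexed by compositions. Exact order conditions are often expressed through sums of this kind; see~\cite{CM}. We estimate the sums from the error of the formula alone (Corollary~\ref{C:sums}). The coefficients of the formula enter only through bounded trigonometric functions, so their size is immaterial.

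In Section~\ref{S:lower} these results are combined to give the main theorem (Theorem~\ref{T:lower}). For a single product it reads:
\begin{quote}
\emph{In a product formula with error at most $\eps$, each $H_j$ is exponentiated at least $c\,(\lambda/\log\lambda)^2$ times.}
\end{quote}

Sections~\ref{S:fractional} and~\ref{S:upper} give the upper bound, and may be read independently of Sections~\ref{S:realizations}--\ref{S:lower}. We first approximate fractional powers of Strang's formula by short products, and then extrapolate to step size zero by means of an alternating product.

\medskip
\noindent{\bf Conventions.} We write $\abs{v}$ for the Euclidean norm of a vector, $\abs{v}_1$ for its $\ell^1$ norm, and $\norm{X}$ for the operator norm of a matrix. Inner products are linear in the first variable. The letters $c$ and $C$ stand for positive absolute constants, which may change from one occurrence to the next. Throughout, $\lambda=\log(1/\eps)$ and $\eps$ is smaller than a suitable absolute constant.

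\section{Product formulas and their linear combinations}\label{S:formulas}

\begin{defi}\label{D:formula}
A \emph{multi-product formula} in $m$ terms is a finite sum
\[M=\sum_\nu a_\nu V_\nu,\]
where the $a_\nu$ are complex numbers and the $V_\nu$ are product formulas in the symbols $H_1,\dots,H_m$. Its \emph{length} is the sum of the lengths of the $V_\nu$, and its \emph{weight} is $\omega=\max(1,\sum_\nu\abs{a_\nu})$. It has \emph{error at most $\eps$} if
\[\bigl\lVert M(H_1,\dots,H_m)-e^{-i(H_1+\cdots+H_m)}\bigr\rVert\le\eps\]
for all Hermitian matrices $H_1,\dots,H_m$ of a common size with $\sum_j\norm{H_j}\le1$.
\end{defi}

A product formula is thus a multi-product formula of weight $1$.

\begin{exa}\label{Ex:Strang} (Strang's formula). For real $h$, the expression
\[U(h)=e^{-ihH_1/2}\cdots e^{-ihH_m/2}\,e^{-ihH_m/2}\cdots e^{-ihH_1/2}\]
is a product formula of length $2m$, and $U(-h)=U(h)^{-1}$. We call it a \emph{step}. The product $U(1/k)^k$ has error $O(k^{-2})$.
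\end{exa}

\begin{exa}\label{Ex:Richardson} (Richardson extrapolation). Multi-product formulas of the form $\sum_\nu a_\nu U(1/k_\nu)^{k_\nu}$ were brought into quantum simulation by Childs and Wiebe~\cite{CW}. Low, Kliuchnikov and Wiebe~\cite{LKW} obtained order $2p$ with $O(p^2\log p)$ steps and weight $O(\log p)$, by placing the step sizes near Chebyshev nodes.
\end{exa}

\section{The dimension of an approximate realization}\label{S:realizations}

Let $0<\beta\le1$. For a word $u$ of length $\ell\ge0$ in two letters $T$ and $W$, put
\[\gamma(u)=\begin{cases}\beta^{\ell+1}/(\ell+1)!&\text{if }u=T^\ell,\\ 0&\text{otherwise.}\end{cases}\]

\begin{defi}\label{D:realization}
A \emph{$(\beta,\delta)$-realization of dimension $n$} consists of two $n\times n$ matrices $W,S$ and two vectors $e,f\in\CC^n$ with the following properties. The matrix $W$ is Hermitian, $\norm W\le1/2$, $\norm S\le1$, and $\abs e,\abs f\le1$. Moreover, on substituting $T=WS$ we have
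\begin{equation}\label{E:realization}
\abs{\ip{uf}{e}-\gamma(u)}\le2^{-\ell}\delta
\end{equation}
for every $\ell\ge0$ and every word $u$ of length $\ell$.
\end{defi}

For the rest of this section we fix an integer $D\ge1$, set
\[\Lambda=24D/\beta,\qquad\rho=\tfrac13\Lambda^{-20},\]
and consider a $(\beta,\delta)$-realization of dimension $n$ with $\delta\le\Lambda^{-26D}$. Our goal is to prove that $n\ge D^2/6$. We begin with the Hankel matrix of $\gamma$.

\begin{prop}\label{P:Hankel}
For every $x=(x_0,\dots,x_{2D-1})\in\CC^{2D}$,
\[\max_{0\le k<2D}\Bigl\lvert\sum_jx_j\gamma(T^{j+k})\Bigr\rvert\ge\Lambda^{-4D}\abs x_1.\]
\end{prop}

\begin{proof}
Put $d=2D$, so that $\Lambda=12d/\beta$, and let $\norm\cdot_2$ be the norm of $L^2[0,1]$. The $k$-th orthonormal polynomial on $[0,1]$ is $\sqrt{2k+1}\,P_k(2t-1)$, where $P_k$ is the Legendre polynomial. Its coefficients alternate in sign, so their absolute values add up to $\sqrt{2k+1}\,P_k(3)\le12^k$. Hence the coefficients of a polynomial $p$ of degree less than $d$ have $\ell^1$ norm at most $12^d\norm p_2$. By symmetry, the same holds for its expansion in powers of $1-t$.

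Let $Y$ be the maximum in the statement, and take $p(t)=\sum_jx_j(\beta t)^j/j!$. The beta integral gives
\[\sum_jx_j\gamma(T^{j+k})=\frac{\beta^{k+1}}{k!}\int_0^1p(t)(1-t)^k\,dt,\]
so for $k<d$ the integral has modulus at most $(d/\beta)^dY$. Expanding $\bar p$ in powers of $1-t$, we find $\norm p_2^2\le12^d\norm p_2(d/\beta)^dY$, that is, $\norm p_2\le\Lambda^dY$. Finally,
\[\abs x_1\le(d/\beta)^d12^d\norm p_2\le\Lambda^{2d}Y.\qedhere\]
\end{proof}

Define a seminorm on $\CC^n$ by
\[\norm v_*^2=\sum_u\abs{\ip{uv}{e}}^2,\]
where $u$ runs over all words in $T$ and $W$. There are $2^\ell$ words of length $\ell$, each of norm at most $2^{-\ell}$. Also, the sums defining $\norm{Tv}_*^2$ and $\norm{Wv}_*^2$ are parts of the sum defining $\norm v_*^2$. Therefore
\begin{equation}\label{E:star}
\norm v_*\le\sqrt2\,\abs v,\qquad\norm{Tv}_*\le\norm v_*,\qquad\norm{Wv}_*\le\norm v_*.
\end{equation}

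\begin{prop}\label{P:Krylov}
Let $v=\sum_{j=0}^{2D-1}x_jT^jf$. Then
\begin{itemize}
\item[(a)] $\norm v_*\ge\frac12\Lambda^{-4D}\abs x_1$;
\item[(b)] $\norm{Wv}_*\le\rho^D\norm v_*$.
\end{itemize}
\end{prop}

\begin{proof}
We have $\norm v_*\ge\abs{\ip{T^kv}{e}}$ for every $k$. By~\eqref{E:realization} and Proposition~\ref{P:Hankel}, it follows that $\norm v_*\ge(\Lambda^{-4D}-\delta)\abs x_1$. This gives (a).

Since $\gamma(uWT^j)=0$ for every word $u$, inequality~\eqref{E:realization} gives $\norm{WT^jf}_*\le\delta$. Together with (a), this yields
\[\norm{Wv}_*\le\delta\abs x_1\le2\Lambda^{-22D}\norm v_*.\]
As $\rho\ge\Lambda^{-21}$, we obtain (b).
\end{proof}

Choose orthonormal coordinates on $\CC^n$ in which
\[\norm v_*^2=\sum_{r=1}^ns_r^2\abs{v_r}^2,\qquad0\le s_r\le\sqrt2.\]
We call $s_1,\dots,s_n$ the \emph{levels} of the realization. For $0<\tau\le1$ let
\[N_\tau(v)^2=\sum_{r=1}^n\min\bigl(1,s_r^2/\tau^2\bigr)\abs{v_r}^2.\]
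The seminorm $N_\tau$ is non-increasing in $\tau$, and
\begin{equation}\label{E:N}
\norm v_*/\sqrt2\ \le\ N_\tau(v)\ \le\ \min\bigl(\abs v,\norm v_*/\tau\bigr).
\end{equation}

The next proposition is the key step. It says that $T$ is very small in most directions, unless many levels lie between $\rho\tau$ and $\tau$.

\begin{prop}\label{P:window}
Let $\rho^{D-1}\le\tau\le1$, and let $\mu$ be the number of indices $r$ with $\rho\tau\le s_r<\tau$.
\begin{itemize}
\item[(a)] For every $v\in\CC^n$ we have $N_\tau(Tv)\le N_{\rho\tau}(Tv)\le2N_{\rho\tau}(v)$.
\item[(b)] The span of $f,Tf,\dots,T^{2D-2}f$ has a subspace of codimension at most $3\mu$ on which
\[N_\tau(Tv)^2\le12\rho\,N_{\rho\tau}(v)^2.\]
\end{itemize}
\end{prop}

\begin{proof}
Let $P$, $Q$ and $R$ be the orthogonal projections onto the coordinates with $s_r\ge\tau$, with $\rho\tau\le s_r<\tau$, and with $s_r<\rho\tau$, respectively. Write $N=N_{\rho\tau}$. For every $z\in\CC^n$,
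\begin{equation}\label{E:projections}
\abs{Pz}\le\frac{\norm z_*}{\tau},\qquad\abs{(P+Q)z}\le N(z),\qquad\norm{Rz}_*\le\rho\tau N(z)\le\rho\tau\abs z.
\end{equation}
By~\eqref{E:N}, \eqref{E:star} and~\eqref{E:projections},
\[N(Tv)\le\abs{T(P+Q)v}+\norm{TRv}_*/(\rho\tau)\le2N(v),\]
which proves (a).

From~\eqref{E:star} and~\eqref{E:projections} we also get, for every $z$,
\begin{equation}\label{E:offdiagonal}
\abs{PWRz}\le\rho N(z),\qquad\abs{PTRz}\le\rho N(z).
\end{equation}
In particular $\norm{PWR}\le\rho$. Since $W$ is Hermitian, taking adjoints gives
\begin{equation}\label{E:adjoint}
\norm{RWP}\le\rho.
\end{equation}

Now let $v$ lie in the span considered in (b), and put $g=Tv$. We impose the conditions
\[Qv=0,\qquad Qg=0,\qquad QWPg=0,\]
which define a subspace of codimension at most $3\mu$. Write $\kappa=N(v)$. By (a), we have $\abs{Pg}\le N(g)\le2\kappa$.

We first show that $W$ nearly annihilates $Pg$. Proposition~\ref{P:Krylov}(b) applies to $g$, and $\rho^D\le\rho\tau$. Hence
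\[\abs{PWg}\le\norm{Wg}_*/\tau\le\rho\norm g_*\le\rho\norm v_*\le2\rho\kappa.\]
Since $Qg=0$ and $QWPg=0$,
\[WPg=PWg-PWRg+RWPg.\]
Each of the last two terms has norm at most $2\rho\kappa$, by~\eqref{E:offdiagonal} and~\eqref{E:adjoint}. Thus $\abs{WPg}\le6\rho\kappa$.

Next we use the factorization $T=WS$. As $Qv=0$, we have $g=WSPv+TRv$. Therefore
\[\abs{Pg}^2=\ip{g}{Pg}=\ip{SPv}{WPg}+\ip{PTRv}{Pg}\le6\rho\kappa^2+2\rho\kappa^2.\]
Finally, using $Qg=0$ and~\eqref{E:projections},
\[N_\tau(g)^2=\abs{Pg}^2+\norm{Rg}_*^2/\tau^2\le8\rho\kappa^2+4\rho^2\kappa^2\le12\rho\kappa^2.\qedhere\]
\end{proof}

We now apply this to $D$ consecutive ranges of levels.

\begin{theo}\label{T:dimension}
Let $D\ge1$ be an integer and let $\delta\le(24D/\beta)^{-26D}$. Then every $(\beta,\delta)$-realization has dimension at least $D^2/6$.
\end{theo}

\begin{proof}
For $0\le j\le D$, put $\tau_j=\rho^{D-j}$. Let $K_j$ be the span of the $D$ vectors
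\[T^jf,\ T^{j+1}f,\ \dots,\ T^{j+D-1}f,\]
and let $\Gamma_j$ be their Gram determinant with respect to the Hermitian form $N_{\tau_j}^2$. By Proposition~\ref{P:Krylov}(a) and~\eqref{E:N}, every eigenvalue of this Gram matrix is at least $\frac19\Lambda^{-8D}$. So the vectors are a basis of $K_j$, the form is positive definite on $K_j$, and
\[\Gamma_D\ge9^{-D}\Lambda^{-8D^2}.\]
On the other hand $N_{\tau_0}(T^jf)\le\abs{T^jf}\le1$, so $\Gamma_0\le1$ by Hadamard's inequality.

For $0\le j<D$, the matrix $T$ sends the chosen basis of $K_j$ to that of $K_{j+1}$. Hence $\Gamma_{j+1}/\Gamma_j$ is the product of the $D$ squared singular values of the map
\[T\colon(K_j,N_{\tau_j})\to(K_{j+1},N_{\tau_{j+1}}).\]
Let $\mu_j$ be the number of indices $r$ with $\tau_j\le s_r<\tau_{j+1}$, and apply Proposition~\ref{P:window} with $\tau=\tau_{j+1}$. By part (a), all the squared singular values are at most $4$. By part (b) and the min-max principle, at least $D-3\mu_j$ of them are at most $12\rho$. Consequently
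\[\Gamma_{j+1}\le4^D(3\rho)^{D-3\mu_j}\,\Gamma_j.\]
This remains true if $D-3\mu_j$ is negative, because $3\rho\le1$.

The intervals $[\tau_j,\tau_{j+1})$ are disjoint, so $\sum_j\mu_j\le n$. Multiplying the $D$ inequalities, and recalling that $3\rho=\Lambda^{-20}$, we obtain
\[\Lambda^{20(D^2-3n)}\le4^{D^2}9^D\Lambda^{8D^2}\le\Lambda^{10D^2}.\]
Thus $D^2-3n\le D^2/2$, as required.
\end{proof}

\begin{rem}
The factorization $T=WS$ cannot be dropped. Without it, and for $\beta\le1/4$, one satisfies~\eqref{E:realization} in dimension $O(\log(1/\delta))$ by taking $W=0$ and letting $T$ be half of a nilpotent shift.
\end{rem}

\section{The corners of a formula}\label{S:corners}

In this section $M=\sum_\nu a_\nu V_\nu$ is a multi-product formula in two terms $A$ and $B$, of weight $\omega$ and error at most $\eps$. It contains at least one exponential of $B$, as one sees by substituting the scalars $A=0$ and $B=\pm1/2$.

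\begin{defi}\label{D:corners}
Read each $V_\nu$ from left to right, keeping a counter that starts at $0$. A factor $e^{-icA}$ adds $c$ to the counter, and a factor $e^{-icB}$ subtracts $c$ from it. Each factor $e^{-icB}$ has two \emph{corners}: one of sign $+1$ just before it, and one of sign $-1$ just after it. The \emph{height} of a corner is the value of the counter there.
\end{defi}

Number the corners $1,\dots,n$, going through the $V_\nu$ one after another and through each from left to right. Thus $n\ge2$ is twice the number of exponentials of $B$. Corner $r$ has a sign $\sigma_r$ and a height $y_r$, and it belongs to a product $V_{\nu(r)}$.

Let $\sigma$ be the column vector $(\sigma_r)$ and $a$ the row vector $(a_{\nu(r)})$. Let $S_0$ be the $n\times n$ matrix with entries
\[(S_0)_{rr'}=\begin{cases}\sigma_r&\text{if $\nu(r)=\nu(r')$ and $r<r'$,}\\ \sigma_r&\text{if $r=r'$ and $\sigma_r=-1$,}\\ 0&\text{otherwise.}\end{cases}\]
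Then $\abs\sigma=\sqrt n$, $\abs a\le\omega\sqrt n$ and $\norm{S_0}\le n$. For real $\eta$, let $Z_\eta=\diag(e^{-i\eta y_1},\dots,e^{-i\eta y_n})$.

We evaluate $M$ on the following matrices. Fix $k\ge1$ and real numbers $\eta_1,\dots,\eta_k$, and index rows and columns by $0,\dots,k$. Let $E_s$ be the matrix unit in position $(s,s-1)$, let $E=E_1+\cdots+E_k$, and put
\[A=\diag(0,\ \eta_1,\ \eta_1+\eta_2,\ \dots,\ \eta_1+\cdots+\eta_k),\qquad B_0=-(1+E)A(1+E)^{-1}.\]

\begin{prop}\label{P:entries}\hfill
\begin{itemize}
\item[(a)] The $(k,0)$ entry of $M(A,B_0)$ is $aZ_{\eta_k}S_0Z_{\eta_{k-1}}\cdots S_0Z_{\eta_1}\sigma$.
\item[(b)] The $(k,0)$ entry of $e^{-i(A+B_0)}$ is the sum of $(-i)^k\eta_1\cdots\eta_k/k!$ and of monomials in $\eta_1,\dots,\eta_k$, each of which omits at least one variable.
\end{itemize}
\end{prop}

\begin{proof}
We have $e^{-icB_0}=(1+E)e^{icA}(1+E)^{-1}$. Moving all diagonal factors to the right gives
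\[V_\nu(A,B_0)=\prod_{r:\,\nu(r)=\nu}\Bigl(1+\sum_{s=1}^ke^{-i\eta_sy_r}E_s\Bigr)^{\sigma_r}\cdot e^{-iyA},\]
where $y$ is the final value of the counter. The last factor does not change column $0$. Expand the inverses as geometric series. A contribution to the $(k,0)$ entry picks $E_k,E_{k-1},\dots,E_1$ from corners $r_k\le r_{k-1}\le\dots\le r_1$, where only corners of sign $-1$ may be repeated. Its value is $\prod_s\sigma_{r_s}e^{-i\eta_sy_{r_s}}$. Multiplying by $a_\nu$ and summing, we obtain (a).

For (b), note that
\[A+B_0=(AE-EA)(1+E)^{-1}=\Bigl(\sum_s\eta_sE_s\Bigr)(1+E)^{-1}.\]
This matrix is strictly lower triangular, and for $s>t$ its $(s,t)$ entry is $(-1)^{s-t-1}\eta_s$. So the $(k,0)$ entry of its $j$-th power is homogeneous of degree $j$. It equals $\eta_1\cdots\eta_k$ for $j=k$ and vanishes for $j>k$.
\end{proof}

The matrix $B_0$ is not Hermitian, so the assumption on the error of $M$ does not apply to it directly. We reach it by analytic continuation.

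\begin{prop}\label{P:continuation}
If $\sum_s\abs{\eta_s}\le1/2$, then the $(k,0)$ entry of $M(A,B_0)-e^{-i(A+B_0)}$ has modulus at most $4\sqrt{\omega\eps}\,(2nk)^k$.
\end{prop}

\begin{proof}
For $\varphi\in\CC$ let
\[O(\varphi)=e^{\varphi(E_1-E_1^*)}\cdots e^{\varphi(E_k-E_k^*)},\qquad B(\varphi)=-O(\varphi)AO(\varphi)^{-1},\]
and let $g(\varphi)$ be the $(k,0)$ entry of $M(A,B(\varphi))-e^{-i(A+B(\varphi))}$. This is an entire function. For real $\varphi$, both $A$ and $B(\varphi)$ are real symmetric of norm at most $1/2$, so $\abs{g(\varphi)}\le\eps$.

Suppose $\abs{\im\varphi}\le1/(nk)$. Then $\norm{O(\varphi)^{\pm1}}\le e^{1/n}$. Each $V_\nu(A,B(\varphi))$ is a product of diagonal unitary matrices and at most $n$ factors $O(\varphi)^{\pm1}$, so its norm is at most $e$. Also $\norm{A+B(\varphi)}\le(1+e)/2<2$. Hence $\abs{g(\varphi)}\le e\omega+e^2\le16\omega$. By the three lines theorem, $\abs{g(\varphi)}\le4\sqrt{\omega\eps}$ for $\abs{\im\varphi}\le1/(2nk)$. By Cauchy's estimate, the coefficient of $\varphi^k$ in $g$ has modulus at most $4\sqrt{\omega\eps}\,(2nk)^k$.

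It remains to identify this coefficient. For $\varphi\ne0$, the matrix $\Delta=\diag(1,\varphi,\dots,\varphi^k)$ commutes with $A$, and
\[\Delta^{-1}O(\varphi)\Delta=e^{E_1-\varphi^2E_1^*}\cdots e^{E_k-\varphi^2E_k^*}.\]
As $\varphi\to0$ this tends to $(1+E_1)\cdots(1+E_k)=1+E$. Thus $\Delta^{-1}B(\varphi)\Delta\to B_0$. The map $X\mapsto\Delta^{-1}X\Delta$ divides the $(k,0)$ entry by $\varphi^k$. So $g(\varphi)/\varphi^k$ tends to the entry in the statement.
\end{proof}

Now fix an integer $q\ge1$ and let
\[W_0=\diag\Bigl(\sin\frac{y_1}{2q},\ \dots,\ \sin\frac{y_n}{2q}\Bigr).\]
The heights are real, so $W_0$ is Hermitian and $\norm{W_0}\le1$. For a composition $\alpha=(\alpha_1,\dots,\alpha_k)$, that is, a non-empty list of positive integers, define the nested sum
\[\Sigma_\alpha=aW_0^{\alpha_k}S_0W_0^{\alpha_{k-1}}\cdots S_0W_0^{\alpha_1}\sigma.\]

\begin{coro}\label{C:sums}
Suppose $\alpha_1+\cdots+\alpha_k\le q$. Then $\Sigma_\alpha$ is within $4\sqrt{\omega\eps}\,(2nq)^k$ of
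\[\begin{cases}(2q)^{-k}/k!&\text{if }\alpha=(1,\dots,1),\\ 0&\text{otherwise.}\end{cases}\]
\end{coro}

\begin{proof}
For $j\ge1$ write $\sin^j(y/2q)=\sum_\eta p_j(\eta)e^{-i\eta y}$. This is a finite sum over frequencies with $\abs\eta\le j/(2q)$, and $\sum_\eta\abs{p_j(\eta)}=1$. The value and the derivative at $y=0$ give
\[\sum_\eta p_j(\eta)=0,\qquad\sum_\eta(-i\eta)p_j(\eta)=\begin{cases}1/(2q)&\text{if }j=1,\\ 0&\text{if }j\ge2.\end{cases}\]
Multiply the two entries of Proposition~\ref{P:entries} by $\prod_sp_{\alpha_s}(\eta_s)$ and sum over $\eta_1,\dots,\eta_k$. The first entry yields $\Sigma_\alpha$. In the second, every monomial that omits a variable is annihilated, and the remaining one yields the value in the statement. All frequencies that occur satisfy $\sum_s\abs{\eta_s}\le1/2$, and $k\le q$. So Proposition~\ref{P:continuation} bounds the difference.
\end{proof}

\section{The lower bound}\label{S:lower}

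After rescaling, the matrices $W_0$ and $S_0$ form an approximate realization.

\begin{prop}\label{P:reduction}
Let $M$, $n$ and $\omega$ be as in Section~\ref{S:corners}, and take $q=\lceil\lambda\rceil$. Then there is a $(\beta,2\sqrt\eps)$-realization of dimension $n$ with $\beta=1/(8n^2q^2\omega)$.
\end{prop}

\begin{proof}
Let $\theta=1/(4nq\omega)$, so that $\theta\le1/8$ and $\beta=\theta/(2nq)$. Put
\[W=\theta W_0,\qquad S=\frac{S_0}{n},\qquad e=\frac{\theta a^*}{\sqrt n},\qquad f=\frac{W_0\sigma}{\sqrt n}.\]
Then $W$ is Hermitian and the four norm conditions of Definition~\ref{D:realization} hold.

Let $u$ be a word of length $\ell$ that contains the letter $T$ exactly $k-1$ times. Then
\[\ip{uf}{e}=\theta^{\ell+1}n^{-k}\,\Sigma_\alpha\]
for a composition $\alpha$ of $\ell+1$ with $k$ parts. All these parts equal $1$ if and only if $u=T^\ell$, and in that case $\theta^{\ell+1}n^{-k}(2q)^{-k}/k!=\gamma(u)$. So for $\ell<q$, Corollary~\ref{C:sums} gives
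\[\abs{\ip{uf}{e}-\gamma(u)}\le4\sqrt{\omega\eps}\,(2q\theta)^{\ell+1}=\frac{4\sqrt{\omega\eps}}{(2n\omega)^{\ell+1}}\le2^{-\ell}\cdot2\sqrt\eps.\]
For $\ell\ge q$, both $\abs{\ip{uf}{e}}$ and $\gamma(u)$ are at most $\theta^\ell\le2^{-\ell}4^{-q}\le2^{-\ell}\eps$. The same bound follows.
\end{proof}

We arrive at the main theorem.

\begin{theo}\label{T:lower}
Let $M$ be a multi-product formula in $m\ge2$ terms, of weight $\omega$ and error at most $\eps$. Then, for each $j$, the number of exponentials of $H_j$ in $M$ is at least
\[c\,\Bigl(\frac{\lambda}{\log(\lambda\omega)}\Bigr)^2,\]
where $c>0$ is an absolute constant. In particular,
\[L_m(\eps)\ge c\,m\,\Bigl(\frac{\log(1/\eps)}{\log\log(1/\eps)}\Bigr)^2.\]
\end{theo}

\begin{proof}
Take $B=H_j$, let $A$ be any other term, and set the remaining terms equal to $0$. This gives a formula in two terms, of weight $\omega$ and error at most $\eps$. Let $n$ be its number of corners, which is twice the number to be estimated. We may assume $n\le\lambda^2$, since otherwise there is nothing to prove. Put
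\[D=\Bigl\lfloor\frac{\lambda}{500\log(\lambda\omega)}\Bigr\rfloor.\]
If $D=0$, the assertion follows from $n\ge2$. Suppose $D\ge1$, and take $q$ and $\beta$ as in Proposition~\ref{P:reduction}. For $\lambda\ge768$,
\[24D/\beta=192\,Dn^2q^2\omega\le768\,\lambda^7\omega\le(\lambda\omega)^8.\]
Therefore
\[(24D/\beta)^{-26D}\ge e^{-208\lambda/500}\ge2e^{-\lambda/2}=2\sqrt\eps.\]
Proposition~\ref{P:reduction} and Theorem~\ref{T:dimension} now give $n\ge D^2/6$, which proves the first assertion. The second follows by taking $\omega=1$ and summing over $j$.
\end{proof}

\begin{rem}
The proof tests the formula only on pairs of real symmetric matrices of norm at most $1/2$ and size at most $\lceil\lambda\rceil+1$. Let $(A,B)$ be the direct sum of a countable dense family of real symmetric pairs of norm at most $1/2$, of all sizes. By continuity, a formula that is within $\eps$ of $e^{-i(A+B)}$ on this one pair of bounded operators passes all the tests. For this pair, then, the lower bound holds even if the coefficients are chosen with full knowledge of $A$ and $B$.
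\end{rem}

\begin{rem}
A formula for $e^{-it(H_1+\cdots+H_m)}$ with $t\ge1$ yields one for $t=1$, on replacing each $H_j$ by $H_j/t$. So the bound holds at every time $t\ge1$. In particular, no family of product formulas has length $O(t\log^b(t/\eps))$ with $b<2$, uniformly in $t\ge1$ and $\eps$.
\end{rem}

\section{Fractional powers of a step}\label{S:fractional}

We turn to the upper bound. Fix Hermitian matrices $H_1,\dots,H_m$ with $\sum_j\norm{H_j}\le1$, and consider the step $U(h)$ of Example~\ref{Ex:Strang} for complex $h$. We have
\begin{equation}\label{E:step}
\norm{U(h)}\le e^{\abs{\im h}},\qquad\norm{U'(h)}\le e^{\abs{\im h}},\qquad\norm{U(h)-1}\le e^{\abs h}-1.
\end{equation}
For $\abs h\le1/2$ the logarithmic series converges, and we may write $\log U(h)=hG(h)$ with $G$ holomorphic. On this disc $\norm{G(h)}\le-2\log(2-\sqrt e)\le3$, by the maximum principle. Since $U(-h)=U(h)^{-1}$, the function $G$ is even. It is skew-Hermitian for real $h$, and $G(0)=-i(H_1+\cdots+H_m)$. For $0<h\le1/2$ and $z\in\CC$, define
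\[U(h)^z=e^{zhG(h)}.\]
This matrix has norm at most $e^{3h\abs{\im z}}$.

To approximate $U(h)^x$, we increase the step size slowly from $0$ to $h$, and compare two copies of this process that are offset by $x$. The doubly exponential profile is borrowed from the quadrature rules of Takahasi and Mori~\cite{TM}.

\begin{prop}\label{P:fractional}
There is an absolute constant $h_*>0$ with the following property. For $0<h\le h_*$, $0\le x\le1$ and $y\ge2$, there is a product of at most $Cy\log y$ steps that is within $Ce^{-y}$ of $U(h)^x$. The step sizes are real and depend only on $h$, $x$ and $y$.
\end{prop}

\begin{proof}
Let $\chi(w)=\frac12(1+\tanh\sinh w)$. In the strip $\abs{\im w}\le1$, the number $\sinh w$ is purely imaginary only if $\re w=0$, and then its modulus is less than $1$. So $\chi$ has no poles in this strip. Moreover $\abs{\re\sinh w}\ge\cos(1)\abs{\sinh\re w}$ there, and hence
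\begin{equation}\label{E:tails}
\abs{\chi(w)-\mathbf 1_{\re w\ge0}}\le C\exp\bigl(-c\,e^{\abs{\re w}}\bigr)\qquad(\abs{\im w}\le1).
\end{equation}
For an integer $j$ and $\abs{\im z}\le y$, write $\chi_j(z)=\chi((j+z)/y)$. By~\eqref{E:tails}, there is an absolute constant $C_1$ such that $\abs{\chi_j(z)}\le C_1$ and $\sum_j\abs{\im\chi_j(z)}\le C_1y$. Let $h_*=1/(C_1+3)$.

For integers $I\le J$ put
\[F_{I,J}(z)=U(h\chi_I(z))\,U(h\chi_{I+1}(z))\cdots U(h\chi_J(z))\;U(h)^{-J-z}.\]
By~\eqref{E:step}, in the strip $\abs{\im z}\le y$ we have $\norm{F_{I,J}(z)}\le e^y$, and also
\begin{align*}
\norm{F_{I-1,J}(z)-F_{I,J}(z)}&\le Ce^y\abs{\chi_{I-1}(z)},\\
\norm{F_{I,J+1}(z)-F_{I,J}(z)}&\le Ce^y\abs{\chi_{J+1}(z)-1}.
\end{align*}
For real $z$ all factors are unitary, and $e^y$ may be omitted from these bounds. By~\eqref{E:tails}, as $I\to-\infty$ and $J\to\infty$ the functions $F_{I,J}$ converge locally uniformly on the strip. The limit $F$ is continuous, holomorphic in the interior, and bounded by $e^y$.

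Since $F_{I,J}(z+1)=F_{I+1,J+1}(z)$, the function $F$ has period $1$. Shifting the contour shows that its $k$-th Fourier coefficient has norm at most $e^{y-2\pi\abs ky}$. Hence $\norm{F(x)-F(0)}\le Ce^{-y}$. By~\eqref{E:tails} again, we can choose $J\le Cy\log y$, depending only on $y$, such that $F_{-J,J}$ is within $Ce^{-y}$ of $F$ on $[0,1]$.

For $0\le z\le1$, the matrix $Y(z)=F_{-J,J}(z)U(h)^{J+z}$ is a product of $2J+1$ real steps, and so is its inverse. By unitarity,
\[Y(0)^{-1}Y(x)=U(h)^{-J}\,F_{-J,J}(0)^{-1}F_{-J,J}(x)\,U(h)^{J+x}\]
is within $Ce^{-y}$ of $U(h)^x$.
\end{proof}

\section{The upper bound}\label{S:upper}

We wish to recover $e^{G(0)}$ from the matrices $e^{G(h)}=U(h)^{1/h}$ with $h>0$. Linear extrapolation of this kind at Chebyshev nodes appears in~\cite{LKW,RWW}. The next proposition is a multiplicative substitute. Its alternating pattern is related to Uhrig's decoupling sequences~\cite{Uh,YL}.

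\begin{prop}\label{P:alternating}
Let $\psi$ be an even, $2\pi$-periodic function with values in the invertible matrices, holomorphic near the strip $\abs{\im\theta}\le s$, where $s>0$. Suppose that $\norm{\psi(\theta)^{\pm1}}\le K$ on the strip. Then, for every integer $N\ge1$,
\[\Bigl\lVert\prod_{j=0}^{2N-1}\psi(\pi j/N)^{(-1)^j}-1\Bigr\rVert\le\frac{K^{2N}+1}{\sinh(Ns/2)},\]
where the factors are multiplied in order of increasing $j$.
\end{prop}

\begin{proof}
Let $\Pi(\theta)=\prod_{j=0}^{2N-1}\psi(\theta+\pi j/N)^{(-1)^j}$ and $\theta_0=\pi/(2N)$. At $\theta=\theta_0$, the arguments of the factors $j$ and $2N-1-j$ add up to $2\pi$, and their exponents are opposite. So the product cancels from the middle outwards, and $\Pi(\theta_0)=1$. Replacing $\theta$ by $\theta+2\pi/N$ permutes the factors cyclically, and thus replaces $\Pi(\theta)$ by a conjugate. Hence $\Pi=1$ at all points $\theta_0+2\pi k/N$ with $k$ an integer.

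It follows that
\[\frac{\Pi(\theta)-1}{\sin\bigl(N(\theta-\theta_0)/2\bigr)}\]
is holomorphic and $4\pi$-periodic on the strip. On the boundary its norm is at most $(K^{2N}+1)/\sinh(Ns/2)$. By the maximum principle the same holds at $\theta=0$, where the denominator has modulus at most $1$.
\end{proof}

\begin{theo}\label{T:upper}
For every $m\ge2$ we have $L_m(\eps)\le C\,m\log^2(1/\eps)$.
\end{theo}

\begin{proof}
Put
\[h(\theta)=\frac{\sin(\theta/2)}{2\sqrt\lambda},\qquad\psi(\theta)=e^{G(h(\theta))},\qquad s=\log\lambda,\qquad N=\Bigl\lceil\frac{8\lambda}{\log\lambda}\Bigr\rceil.\]
For $\abs{\im\theta}\le s$ we have $\abs{h(\theta)}\le\cosh(s/2)/(2\sqrt\lambda)<1/2$. Since $G$ is even, $\psi$ is even and $2\pi$-periodic. So Proposition~\ref{P:alternating} applies with $K=e^3$. We have $Ns/2\ge4\lambda$ and, for large $\lambda$, $6N\le\lambda$. The bound in that proposition is then at most $\eps/2$.

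Write $h_j=h(\pi j/N)$. As $\psi$ is unitary on the real axis, we conclude that $\psi(0)=e^{-i(H_1+\cdots+H_m)}$ is within $\eps/2$ of the inverse of
\[\prod_{j=1}^{2N-1}\bigl(U(h_j)^{1/h_j}\bigr)^{(-1)^j}.\]
For large $\lambda$, these $h_j$ all lie in $(0,h_*]$. Split each $1/h_j$ into its integer and fractional parts. Since $h_j\ge\min(j,2N-j)/(2N\sqrt\lambda)$, the integer parts account for at most
\[4N\sqrt\lambda\,(1+\log N)\le C\lambda^{3/2}\]
steps. To the fractional parts we apply Proposition~\ref{P:fractional} with $y=2\lambda$. This takes at most $CN\lambda\log\lambda\le C\lambda^2$ further steps. All factors are unitary, so it adds at most $CNe^{-2\lambda}\le\eps/2$ to the error.

The inverse of a step is a step, each step has length $2m$, and all step sizes depend on $\eps$ alone. We have thus obtained a product formula with error at most $\eps$ and length at most $Cm\lambda^2$.
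\end{proof}

Theorems~\ref{T:lower} and~\ref{T:upper} together determine the exponent.

\begin{coro}\label{C:exponent}
As $\eps\to0$, uniformly in $m\ge2$,
\[L_m(\eps)=m\,\bigl(\log(1/\eps)\bigr)^{2+o(1)}.\]
For any fixed $b>0$, the same estimate holds for the least length of a multi-product formula with error at most $\eps$ and weight at most $\log^b(1/\eps)$.
\end{coro}

\begin{rem}
The two bounds differ by a factor of order $(\log\log(1/\eps))^2$. We do not know where the true order of $L_m(\eps)$ lies within this range.
\end{rem}

\end{document}
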